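\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem*{Qu*}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\sHom}{\mathcal{H}om}
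\newcommand{\ms}{\mathrm{SS}}

\begin{document}

\title[Orderability and bounded oscillation]{Orderability, bounded oscillation, and spectral numbers without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the oscillation norm of Colin and Sandon can be bounded on a closed orderable contact manifold. This happens for the cosphere bundle of every closed manifold that fibres over a product, and for every tight contact structure on the three-torus. On these manifolds all conjugation invariant norms compatible with the order are bounded, and all monotone homogeneous quasimorphisms vanish. In the other direction, we construct conjugation invariant spectral numbers in the spirit of Albers and Merry without using a periodic Reeb flow. They show that the oscillation norm of a cosphere bundle is unbounded if the base has a compact universal cover whose rational cohomology is generated by one element.
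\end{abstract}

\maketitle

\section{Introduction and Results}\label{sec:intro}

Let $(\Sigma,\xi)$ be a closed connected cooriented contact manifold, and let $\G=\widetilde{\mathrm{Cont}}_0(\Sigma,\xi)$ be the universal cover of the identity component of its contactomorphism group. We fix a contact form with Reeb flow $\theta^t$, and write $\theta^T\in\G$ also for the class of the path $\{\theta^{tT}\}_{0\le t\le1}$. Following Eliashberg and Polterovich \cite{EP}, put
\begin{equation}
\varphi\le\psi\quad\Longleftrightarrow\quad\psi\varphi^{-1}\text{ is generated by a non-negative contact Hamiltonian},
\end{equation}
and call $\Sigma$ \emph{orderable} if this is a partial order on $\G$. The \emph{oscillation pseudonorm} $\|\cdot\|_\osc$ of Colin and Sandon \cite{CS} counts the embedded monotone isotopies that are needed to reach an element of $\G$. It is conjugation invariant, and it is a norm exactly when $\Sigma$ is orderable. It is bounded for the standard spheres of dimension at least three, which are not orderable \cite{EKP}, and unbounded for the standard projective spaces, which are. Unboundedness has since been proved for many more closed orderable manifolds (see Remark \ref{rmk:history}), and the following has remained open.

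\begin{Qu*}
Is the oscillation norm unbounded for every closed orderable contact manifold? Does every such manifold at least have some unbounded conjugation invariant norm on $\G$ that is compatible with the order?
\end{Qu*}

The answer to both questions is no. We treat two classes of contact manifolds, labelled \textbf{(F)} and \textbf{(R)}, which lie on opposite sides of the problem. The terms used below are defined in Section \ref{sec:prelim}.

\begin{description}
\item[Assumption (F)] $\Sigma$ is a finite cover of the cosphere bundle $S^*M$ of a closed connected manifold $M$ that admits a submersion onto $N_1\times N_2$, where $N_1$ and $N_2$ are closed connected manifolds of positive dimension. We set
\[
k:=2(\dim N_1+\dim N_2+2).
\]
\end{description}

\begin{Thm}\label{thm:F}
Let $\Sigma$ satisfy Assumption \textbf{\emph{(F)}}. For every $\varepsilon>0$ and every $\varphi\in\G$ there exist $h_1,\dots,h_k\in\G$ such that
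\begin{equation}\label{eq:main}
\varphi\le (h_1\theta^\varepsilon h_1^{-1})\cdots(h_k\theta^\varepsilon h_k^{-1}).
\end{equation}
\end{Thm}

The point is that $k$ depends neither on $\varphi$ nor on $\varepsilon$.

\begin{Cor}\label{cor:bounded}
Let $\Sigma$ satisfy Assumption \textbf{\emph{(F)}}.
\begin{enumerate}
\item One has $\|\varphi\|_\osc\le 2k$ for all $\varphi\in\G$.
\item Every conjugation invariant pseudonorm on $\G$ that is compatible with the order is bounded.
\item Every monotone homogeneous quasimorphism on $\G$ is zero.
\end{enumerate}
\end{Cor}

\begin{Cor}\label{cor:answer}
In every odd dimension $\ge3$ there are closed orderable contact manifolds whose oscillation norm is bounded. The cosphere bundles $S^*\mathbb T^n$ with $n\ge2$ are examples, and so are all tight contact structures on $\mathbb T^3$. For each of these the oscillation norm is at most $16$.
\end{Cor}

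\begin{proof}[Proof of Corollary \ref{cor:bounded}]
(1) Take $\varepsilon$ smaller than all periods of closed Reeb orbits. Theorem \ref{thm:F} gives a product $P$ of $k$ conjugates of $\theta^\varepsilon$ with $\varphi\theta^1\le P$. The element $P$ is reached from the identity by $k$ positive embedded isotopies. Let $\gamma_t$ be a non-negative path representing $P(\varphi\theta^1)^{-1}$. Then $t\mapsto\gamma_t^{-1}P\theta^{-t}$ runs from $P$ to $\varphi$ and has a strictly negative Hamiltonian. Its vector field vanishes nowhere, so this path can be cut into finitely many negative embedded pieces. Thus $\nu^+(\varphi)\le k$ in the notation of Definition \ref{def:norms}. The same holds for $\varphi^{-1}$.

(2) For $T\ge0$ Theorem \ref{thm:F} gives $\id\le\theta^T\le P$ with $P$ a product of $k$ conjugates of $\theta^1$. Hence $\|\theta^T\|\le k\|\theta^1\|$. Given $\varphi$, choose $T$ with $\id\le\varphi\theta^T\le\theta^{2T}$. Then $\|\varphi\|\le\|\theta^{2T}\|+\|\theta^T\|\le2k\|\theta^1\|$.

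(3) A homogeneous quasimorphism $\mu$ is conjugation invariant. If it is monotone and has defect $\delta$, then \eqref{eq:main} gives $\mu(\varphi)\le k\mu(\theta^1)+(k-1)\delta$ for all $\varphi$. A homogeneous function that is bounded above is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:answer}]
All cosphere bundles of closed manifolds are orderable, since their Rabinowitz Floer homology does not vanish \cite[Section 1]{AM}; see also \cite{EP,EKP,CN}. By Kanda \cite{Kanda} and Giroux \cite{Giroux}, each tight contact structure on $\mathbb T^3$ is contactomorphic to a finite cover of $S^*\mathbb T^2$. The lifted flat geodesic flow has no contractible closed orbits, so these covers are orderable by \cite{AFM}. Now apply Corollary \ref{cor:bounded} with $N_1=N_2=S^1$ and $k=8$.
\end{proof}

\begin{Rmk}\label{rmk:history}
Unbounded norms on $\G$ have been obtained from Givental's non-linear Maslov index and related quasimorphisms \cite{Givental,CS,BZ,Zapolsky}, from spectral selectors on lens spaces \cite{AAS}, and directly from the order by Fraser, Polterovich and Rosen \cite{FPR}. Arlove \cite{Arlove} proved that the oscillation norm is unbounded on every strongly orderable closed contact manifold with a periodic Reeb flow. Boundedness was known for the spheres \cite{CS,FPR} and, by Courte and Massot \cite{CM}, for manifolds supported by an open book with flexible pages. To our knowledge none of these bounded examples is known to be orderable. Closedness matters in the Question: for compactly supported isotopies of $\R^{2n+1}$ the oscillation norm is non-degenerate and bounded \cite{CS}.
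\end{Rmk}

\begin{Ex}
The manifold $S^*M$ satisfies Assumption \textbf{(F)} in the following cases.
\begin{itemize}
\item $M$ is a product of two closed connected manifolds of positive dimension, or a bundle with closed fibres over such a product. This gives simply connected examples, such as $S^*(S^2\times S^2)$.
\item $M$ fibres over $\mathbb T^2$, as does every nilmanifold of dimension at least two. Here $k=8$ whatever the dimension of $M$.
\item $M$ is a compact connected Lie group of dimension at least two whose Lie algebra is not simple.
\end{itemize}
\end{Ex}

\subsection{Spectral numbers without periodicity}

This work started from the method of Albers and Merry \cite{AM}. To a non-zero class $Z$ in Rabinowitz Floer homology they attach a spectral number $c(\varphi,Z)$, the least level of the action filtration of $\varphi$ to which $Z$ lifts. It decreases along non-negative isotopies, it lies in the spectrum of translated points, and $c(\theta^T,Z)=c(\id,Z)-T$. This is what proves orderability. If the Reeb flow is $1$-periodic, they show, building on Sandon \cite{Sandon}, that $\lceil c(\varphi,Z)\rceil$ is conjugation invariant. Invariants of this kind are a basic source of unbounded norms, so one would like to know what remains of them without periodicity.

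Under Assumption \textbf{(F)}, Theorem \ref{thm:F} shows that no monotone, conjugation invariant and subadditive version can be unbounded. It also shows that on $S^*M$ the function $c(\cdot,Z)$ is not bounded below on products of $k$ conjugates of $\theta^\varepsilon$. Our second result says that the method does survive under a cohomological hypothesis.

\begin{description}
\item[Assumption (R)] $\Sigma=S^*M$, where $M$ is a closed connected manifold of positive dimension whose universal cover $\widetilde M$ is compact, and the ring $H^*(\widetilde M;\Q)$ is generated by one element.
\end{description}

\begin{Thm}\label{thm:R}
Let $\Sigma$ satisfy Assumption \textbf{\emph{(R)}}. There is a function $\bar c:\G\to\Z_{\ge0}$ such that:
\begin{enumerate}
\item $\bar c(\id)=0$ and $\bar c(\varphi\psi)\le\bar c(\varphi)+\bar c(\psi)$.
\item $\bar c(\psi\varphi\psi^{-1})=\bar c(\varphi)$.
\item If $\varphi\le\psi$ then $\bar c(\varphi)\ge\bar c(\psi)$.
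\item If $\varphi$ is represented by a path $\{\varphi_t\}$ such that $\varphi_t$ has no discriminant point for $0<t\le1$, then $\bar c(\varphi)\le1$.
\item $\bar c(\theta^{-T})\to\infty$ as $T\to\infty$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:unbounded}
Under Assumption \textbf{\emph{(R)}} the oscillation and discriminant norms are unbounded. In particular, if $M=M_1\times\dots\times M_r$ and each $S^*M_i$ satisfies Assumption \textbf{\emph{(R)}}, then the oscillation norm of $S^*M$ is unbounded if and only if $r=1$.
\end{Cor}

\begin{proof}
By (4) an embedded piece contributes at most $1$ to $\bar c$, and by (1) and (3) a non-negative piece contributes $0$. Subadditivity gives $\bar c(\varphi)\le\|\varphi\|_\disc$ and $\bar c(\varphi)\le\nu^-(\varphi)\le\|\varphi\|_\osc$. Now use (5). For $r\ge2$ use Corollary \ref{cor:bounded}.
\end{proof}

\begin{Ex}
Assumption \textbf{(R)} holds for all simply connected rational homology spheres, such as the Wu manifold $SU(3)/SO(3)$, and for the complex quadrics of odd complex dimension $\ge3$. For the Wu manifold and these quadrics the \emph{integral} cohomology ring is not generated by one element. By the contact Bott--Samelson theorem \cite{Dahinden} their cosphere bundles carry no positive loop of contactomorphisms, let alone a periodic Reeb flow. So they are out of reach of the constructions of \cite{AM,FPR,Arlove} that rely on such a flow.
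\end{Ex}

\begin{Rmk}
A $1$-periodic Reeb flow helps because $\theta^1$ is central in $\G$; this is also the basis of \cite{FPR}. To prove Theorem \ref{thm:R} we let $\G$ act on sheaves, following Guillermou, Kashiwara and Schapira \cite{GKS}. We then replace the missing central loop by a functor that commutes with this action. That functor is a variant of the spherical twists of Seidel and Thomas \cite{ST}. Its construction was suggested by the non-nilpotent classes that Goresky and Hingston \cite{GH} found in the loop cohomology of spheres and projective spaces.

The proof of Theorem \ref{thm:F} is elementary. The commutator identity in Lemma \ref{lem:piece} is a standard displacement trick, see Burago, Ivanov and Polterovich \cite{BIP}. The new step is Proposition \ref{prop:vertical}, which splits an arbitrarily long fibrewise geodesic flow into a fixed number of displaceable pieces.
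\end{Rmk}

\begin{Rmk}
Theorem \ref{thm:F} says nothing about norms that are not compatible with the order. We do not know whether the discriminant norm is bounded under Assumption \textbf{(F)}. There is no conflict with the known unbounded invariants of $S^*\mathbb T^n$, namely the shape invariants of \cite{EP} and the order selectors of \cite{AA}. These are not simultaneously conjugation invariant and subadditive.
\end{Rmk}

\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonians and the order}

We lift contactomorphisms to homogeneous symplectomorphisms of the symplectization, and regard contact Hamiltonians as functions on it that are homogeneous of degree one. Subsets of $\Sigma$ are identified with cones. For $\Sigma=S^*M$ the symplectization is $T^*M\setminus0$. The Hamiltonian of the Reeb flow is denoted by $E$; it is positive.

If $F_t$ and $G_t$ generate the paths $\varphi_t$ and $\psi_t$, then
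\begin{equation}\label{eq:product}
F_t+G_t\circ\varphi_t^{-1}\quad\text{generates}\quad\varphi_t\psi_t.
\end{equation}
The relation $\le$ is transitive and invariant under left and right multiplication. By \eqref{eq:product}, the inequality $F_t\le G_t$ for all $t$ implies $\varphi\le\psi$. In particular every $\varphi\in\G$ satisfies $\theta^{-T}\le\varphi\le\theta^T$ for large $T$. If $\Sigma'\to\Sigma$ is a finite cover, then lifting isotopies defines an order preserving homomorphism from the group $\G$ of $\Sigma$ to that of $\Sigma'$. It takes Reeb flows to Reeb flows.

\subsection{Conjugation invariant norms}

A \emph{conjugation invariant pseudonorm} is a subadditive function $\|\cdot\|:\G\to[0,\infty)$ that vanishes at $\id$ and is invariant under inversion and conjugation. It is \emph{compatible with the order} if $\id\le\varphi\le\psi$ implies $\|\varphi\|\le\|\psi\|$. A function $\mu:\G\to\R$ is a \emph{homogeneous quasimorphism} if $\mu(\varphi^j)=j\mu(\varphi)$ for $j\in\Z$ and the \emph{defect} $\sup|\mu(\varphi\psi)-\mu(\varphi)-\mu(\psi)|$ is finite. It is \emph{monotone} if it preserves $\le$.

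A \emph{discriminant point} of a contactomorphism is a fixed point at which the conformal factor is $1$. Equivalently, it is a fixed ray of points of the homogeneous lift. An isotopy $\{\varphi_t\}_{a\le t\le b}$ is \emph{embedded} if $\varphi_t\varphi_s^{-1}$ has no discriminant point whenever $s\ne t$.

\begin{Def}[\cite{CS}]\label{def:norms}
The \emph{discriminant norm} $\|\varphi\|_\disc$ is the least number of embedded pieces in a path representing $\varphi$. Next consider paths representing $\varphi$ that consist of finitely many embedded pieces, each of which is non-negative or non-positive. Let $\nu^+(\varphi)$ be the least possible number of non-negative pieces, and $\nu^-(\varphi)=\nu^+(\varphi^{-1})$ the least possible number of non-positive ones. The \emph{oscillation pseudonorm} is
\[
\|\varphi\|_\osc:=\nu^+(\varphi)+\nu^-(\varphi).
\]
\end{Def}

\subsection{Sheaf quantization}\label{sub:sheaves}

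This subsection is needed only for Section \ref{sec:spectral}. Let $M$ be a closed connected manifold of dimension $n$. We write $\Sh(M)$ for the unbounded derived $\infty$-category of sheaves of $\Q$-vector spaces, and $\ms$ for the microsupport \cite{KS}. The standard microsupport estimates are collected in this setting in \cite[Section 2]{KL}.

Objects of $\Sh(M\times M)$ are called \emph{kernels}. They are the same thing as colimit preserving $\Q$-linear endofunctors of $\Sh(M)$, and we denote their composition by juxtaposition. The identity functor $\one$ has kernel $\Q_\Delta$. The inclusion $\iota:\Loc(M)\to\Sh(M)$ of the locally constant objects has a left adjoint $\ell$. Put $\Pi:=\iota\ell$, with unit $\one\to\Pi$. We use the following facts.

\begin{enumerate}
\item[(S1)] \cite[Theorem 3.7 and Remark 3.9]{GKS}. Let $\{\varphi_t\}_{t\in I}$ be a contact isotopy of $S^*M$ with Hamiltonian $F_t$, where $I\ni0$ is an open interval and $\varphi_0=\id$. There is a unique locally bounded $K\in\Sh(M\times M\times I)$ whose slice $K_0$ is $\one$ and whose microsupport outside the zero section is
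\begin{equation}\label{eq:movie}
\big\{\big(\varphi_t(p),-p,(t,-F_t(\varphi_t(p)))\big)\;\big|\;p\in T^*M\setminus0,\ t\in I\big\}.
\end{equation}
Each slice $K_t$ is invertible. Up to isomorphism $K_1$ depends only on the class $\varphi\in\G$ of the path. We denote it by $K_\varphi$. One has $K_{\varphi\psi}\cong K_\varphi K_\psi$.
\item[(S2)] \cite[Proposition 4.8]{GKS}. If $F_t\ge0$, there are \emph{continuation morphisms} $K_s\to K_t$ for $s\le t$.
\item[(S3)] The category $\Loc(M)$ is equivalent to that of modules over $C_*(\Omega M;\Q)$. Let $P_x\in\Loc(M)$ corepresent the stalk at $x$; its stalks are the chains on the spaces of paths starting at $x$. For every open ball $U\ni x$ one has $\Pi\Q_U\cong P_x$. Consequently the kernel of $\Pi$ is locally constant on $M\times M$, with stalks $C_*(\Omega M;\Q)[n]$. In particular it is bounded above in cohomological degree.
\item[(S4)] \cite[Theorem 1.2]{Kuo}. For $\F\in\Sh(M)$, the sheaf $\Pi\F$ is the colimit of the images of $\F$ under all non-negative isotopies, taken along the continuation morphisms. Since the Reeb flow is cofinal among such isotopies,
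\[
\Pi\F\cong\operatorname*{colim}_{T\to\infty}K_{\theta^T}\F .
\]
\end{enumerate}

\begin{Def}
A morphism $a$ of sheaves or of kernels is a \emph{$\Pi$-equivalence} if $\Pi a$ is an isomorphism.
\end{Def}

\begin{Lemma}\label{lem:loc}
For $K$ as in \emph{(S1)}, the sheaf $\Pi K$ is locally constant on $M\times M\times I$. There are isomorphisms of functors $K_\varphi\iota\cong\iota$ and $\Pi K_\varphi\cong\Pi$. Continuation morphisms are $\Pi$-equivalences.
\end{Lemma}

\begin{proof}
Every covector in \eqref{eq:movie} has non-zero components along both factors $M$. By the microsupport estimate for compositions, composing $K$ on either side with a locally constant object gives an object with microsupport in the zero section. This applies to $\Pi K$, by (S3), and to $KL$ for $L\in\Loc(M)$. A locally constant sheaf on a product with $I$ is pulled back from the other factor. So its slices are canonically isomorphic, and its continuation morphisms are isomorphisms.
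\end{proof}

\section{Fibrations and boundedness}\label{sec:fibrations}

In this section we prove Theorem \ref{thm:F}. It is convenient to name the elements that satisfy an inequality like \eqref{eq:main}.

\begin{Def}
Let $\B_j\subset\G$ be the set of those $\varphi$ such that, for every $\varepsilon>0$, some product of $j$ conjugates of $\theta^\varepsilon$ is $\ge\varphi$. An open set $U\subset\Sigma$ is \emph{$j$-small} if $\B_j$ contains every element generated by a Hamiltonian with compact support in $[0,1]\times U$.
\end{Def}

The set $\B_j$ is conjugation invariant, it contains everything that lies below one of its elements, and $\B_i\B_j\subset\B_{i+j}$. It does not depend on the contact form, because any two Reeb Hamiltonians are bounded by multiples of each other. Our aim is to show that $\G=\B_k$.

\subsection{The vertical geodesic flow}

Let $\pi:M\to N$ be a submersion between closed connected manifolds with $\dim N\ge1$, and let $\Sigma=S^*M$. By Ehresmann's theorem $\pi$ is a fibre bundle. Define
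\begin{equation}
Z_\pi:=\{p\in T^*M\setminus0\mid p|_{\ker d\pi}=0\},\qquad U_\pi:=\Sigma\setminus Z_\pi .
\end{equation}
Choose a metric on the bundle $\ker d\pi$ and put
\begin{equation}
H(p):=\big|\,p|_{\ker d\pi}\big| .
\end{equation}
This function is continuous and homogeneous, and it is smooth and positive on $U_\pi$. We regard functions on $N$ as functions on $T^*M$, homogeneous of degree zero.

\begin{Lemma}\label{lem:complete}
For every $\chi\in C^\infty(N)$ the Hamiltonian flow of $\chi H$ on $U_\pi$ is complete. It preserves $H$ and the projection to $N$.
\end{Lemma}

\begin{proof}
Trivialize $\pi$ over a chart of $N$, with fibre $\Phi$. Use coordinates $(y,\eta)$ on $T^*N$ and $w\in T^*\Phi$. Then $H=H_y(w)$ does not depend on $\eta$, and Hamilton's equations are
\[
\dot y=0,\qquad\dot w=\chi(y)X_{H_y}(w),\qquad\dot\eta=-\partial_y(\chi H_y)(w).
\]
So $y$ is constant, $w$ stays on a compact positive level set of $H_y$, and $\eta$ grows at most linearly.
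\end{proof}

\begin{Lemma}\label{lem:piece}
Let $A\subset N$ be a finite union of disjoint smoothly embedded closed balls. Let $F$ be an autonomous Hamiltonian whose support is a compact subset of $U_\pi$ lying over $A$. Then the element $\varphi\in\G$ generated by $F$ belongs to $\B_2$.
\end{Lemma}

\begin{proof}
Fix $\varepsilon>0$. We proceed in three steps.

\textbf{Step 1.} Choose a closed coordinate ball $B\subset N$ and a trivialization of $\pi$ near $B$. Since $U_\pi$ does not depend on the metric, we may assume that over $B$ the fibre metric is constant in this trivialization. Let $\beta\ge0$ be a smooth function on $N$ that is positive exactly on the interior of $B$. Lift the vector field $\beta\,\partial_{y_1}$ to a vector field $X$ on $M$ by means of the trivialization. After multiplying $\beta$ by a small constant we have $|p(X)|\le\frac\varepsilon2E(p)$ for all $p$. The element $g\in\G$ generated by the Hamiltonian $p\mapsto p(X)$ therefore satisfies
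\begin{equation}\label{eq:g}
g\le\theta^{\varepsilon},\qquad g^{-1}\le\theta^{\varepsilon/2}.
\end{equation}
It preserves $H$, and it covers the time-one map $\bar g$ of $\beta\,\partial_{y_1}$. The coordinate $y_1$ increases strictly along orbits in the interior of $B$. So there is a small open ball $B'\subset B$ such that the sets $\bar g^j(B')$, $j\ge0$, are pairwise disjoint.

\textbf{Step 2.} There is an isotopy of $N$ that carries $A$ into $B'$. To find one, choose an isotopy that moves the centres of the balls into $B'$, and precede it by an isotopy that shrinks the balls sufficiently towards their centres. Lift this isotopy to $M$ using a connection, and then to $T^*M$. The lift preserves $U_\pi$. Conjugating $\varphi$ by it, we may assume that $F$ is supported in $U_\pi$ over $B'$. By compactness of the support there is a constant $C>0$ with $F\le CH$.

\textbf{Step 3.} Let $m$ be a positive integer. For $j\ge0$ let $\psi_j\in\G$ be generated by $\frac1mF\circ g^{-j}$. Then $\varphi=\psi_0^m$ and $\psi_{j+1}=g\psi_jg^{-1}$. The Hamiltonians of the $\psi_j$ have disjoint supports, so the $\psi_j$ commute in $\G$. Put $h:=\prod_{j=0}^{m-1}\psi_j^{m-j}$. Then
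\[
hgh^{-1}g^{-1}=\prod_{j=0}^{m-1}\psi_j^{m-j}\prod_{j=0}^{m-1}\psi_{j+1}^{-(m-j)}=\psi_0^m\,(\psi_1\cdots\psi_m)^{-1},
\]
and hence
\begin{equation}\label{eq:commutator}
\varphi=(hgh^{-1})\,g^{-1}\,(\psi_1\cdots\psi_m).
\end{equation}
The last factor is generated by $\frac1m\sum_{j=1}^mF\circ g^{-j}$. The summands have disjoint supports, and each is at most $CH$ because $g$ preserves $H$. So this Hamiltonian is at most $\frac CmH$. Since $H/E$ is bounded, we get $\psi_1\cdots\psi_m\le\theta^{\varepsilon/2}$ for large $m$. Now \eqref{eq:g} and \eqref{eq:commutator} give $\varphi\le(h\theta^\varepsilon h^{-1})\theta^\varepsilon$.
\end{proof}

\begin{Prop}\label{prop:vertical}
The open set $U_\pi$ is $2(\dim N+1)$-small.
\end{Prop}

\begin{proof}
Let $r=\dim N$. Take a handle decomposition of $N$ in which handles of the same index are disjoint, and thicken the handles slightly. This gives sets $A_0,\dots,A_r$, each a finite union of disjoint closed balls, whose interiors cover $N$. Let $\chi_0,\dots,\chi_r$ be a subordinate partition of unity.

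Let $\varphi$ be generated by a Hamiltonian $G_t$ supported in a compact set $L\subset U_\pi$. Choose $T>0$ such that $G_t\le TH$ for all $t$. By Lemma \ref{lem:complete} the Hamiltonian $T\chi_iH$ has a complete flow $\hat\varphi_i^t$ on $U_\pi$. The set
\[
L':=\big\{\hat\varphi_r^{\,t_r}\cdots\hat\varphi_0^{\,t_0}(p)\;\big|\;p\in L,\ t_0,\dots,t_r\in[-1,0]\big\}
\]
is therefore a compact subset of $U_\pi$. Choose a smooth function $\kappa:\Sigma\to[0,1]$ with compact support in $U_\pi$ that equals $1$ near $L'$. Put $F_i:=T\kappa\chi_iH$, and let $\varphi_i^t$ be its flow.

By \eqref{eq:product} the path $\varphi_0^t\cdots\varphi_r^t$, $0\le t\le1$, is generated by
\[
\widetilde F_t=\sum_{i=0}^rF_i\circ\varphi_{i-1}^{-t}\cdots\varphi_0^{-t}.
\]
This is non-negative everywhere. Now let $p\in L$. The trajectory segments of the flows $\hat\varphi_j$ that lead from $p$ to $\hat\varphi_{i-1}^{-t}\cdots\hat\varphi_0^{-t}(p)$ lie in $L'$. So they are also trajectories of the flows $\varphi_j$, and $\kappa=1$ at their endpoint. By Lemma \ref{lem:complete} the functions $H$ and $\chi_i$ are constant along them. Thus
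\[
\widetilde F_t(p)=\sum_{i=0}^rT\chi_i(p)H(p)=TH(p)\qquad\text{for }p\in L .
\]
It follows that $G_t\le\widetilde F_t$ everywhere, and so $\varphi\le\varphi_0^1\cdots\varphi_r^1$. Each of the $r+1$ factors lies in $\B_2$ by Lemma \ref{lem:piece}.
\end{proof}

\subsection{Combining two small sets}

The next statement holds on any closed contact manifold.

\begin{Prop}\label{prop:two}
Let $Z_1,Z_2\subset\Sigma$ be disjoint closed sets such that $\Sigma\setminus Z_i$ is $k_i$-small for $i=1,2$. If $Z_2$ is invariant under the Reeb flow of some contact form, then $\G=\B_{k_1+k_2}$.
\end{Prop}

\begin{proof}
We use a contact form whose Reeb flow $\theta^t$ preserves $Z_2$. It suffices to show that $\theta^T\in\B_{k_1+k_2}$ for every $T>0$.

Choose an autonomous Hamiltonian $f_1\ge0$ with compact support in $\Sigma\setminus Z_1$ such that $f_1>TE$ on $Z_2$. The set $L:=\{f_1\le TE\}$ is compact and disjoint from $Z_2$. Since $Z_2$ is invariant, the same is true of
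\[
L':=\bigcup_{0\le t\le T}\theta^t(L).
\]
Choose an autonomous Hamiltonian $f_2\ge0$ with compact support in $\Sigma\setminus Z_2$ such that $f_2\ge TE$ on $L'$. Let $\varphi_i^t$ be the flow of $f_i$.

By \eqref{eq:product}, and because $\varphi_1^t$ preserves $f_1$, the path $\varphi_1^t\theta^{-tT}\varphi_2^t$ is generated by
\[
\big(f_1-TE+f_2\circ\theta^{tT}\big)\circ\varphi_1^{-t}.
\]
The function in brackets is non-negative. Outside $L$ this holds because $f_1>TE$, and on $L$ it holds because $f_2\circ\theta^{tT}\ge TE\circ\theta^{tT}=TE$. Hence $\id\le\varphi_1^1\theta^{-T}\varphi_2^1$. This is equivalent to $\theta^T\le\varphi_2^1\varphi_1^1$, and the right-hand side lies in $\B_{k_1+k_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
Assume first that $\Sigma=S^*M$. Let $(\pi_1,\pi_2):M\to N_1\times N_2$ be the given submersion. The sets $Z_{\pi_1}$ and $Z_{\pi_2}$ are disjoint. Indeed, if $\pi_1^*\eta_1=\pi_2^*\eta_2$ at some point, then $(\pi_1,\pi_2)^*(\eta_1,-\eta_2)=0$ there, and so $\eta_1=\eta_2=0$. By Proposition \ref{prop:vertical} the complement of $Z_{\pi_i}$ is $2(\dim N_i+1)$-small.

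Choose metrics on $M$ and $N_2$ for which $\pi_2$ is a Riemannian submersion. A geodesic that is horizontal at one point is horizontal everywhere, so the geodesic flow preserves $Z_{\pi_2}$. Proposition \ref{prop:two} now gives $\G=\B_k$.

If $\Sigma$ is a finite cover of $S^*M$, lift the inequality \eqref{eq:main} for $\varphi=\theta^T$ to $\Sigma$. This shows that the lifted Reeb flow lies in $\B_k$ for all $T$, and hence so does every element.
\end{proof}

\section{Spectral numbers and unboundedness}\label{sec:spectral}

We now turn to Assumption \textbf{(R)}. It is enough to prove Theorem \ref{thm:R} for $\widetilde M$. Indeed, we can then compose $\bar c$ with the lifting homomorphism, and the lift of a contactomorphism without discriminant points has none either. So throughout this section we assume:

\begin{description}
\item[Assumption (R), simply connected case] $\Sigma=S^*M$, where $M$ is closed and simply connected of dimension $n\ge2$, and $H^*(M;\Q)$ is generated by one element.
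\end{description}

The cohomological hypothesis enters only through the following lemma, which is proved in Appendix \ref{app:z}.

\begin{Lemma}\label{lem:z}
There are an integer $d>0$ and a natural transformation $z:\id[d]\to\id$ of the identity functor of $\Loc(M)$ such that the cone of $z:P_x[d]\to P_x$ has stalks with finite-dimensional total cohomology.
\end{Lemma}

\subsection{A substitute for the Reeb loop}

Let $C$ be the cone of the unit $K_{\theta^{-1}}\to\Pi K_{\theta^{-1}}$. By (S1), (S3) and Lemma \ref{lem:loc} it is bounded above. Since $M\times M$ has finite flabby dimension, the groups $\Hom(\Q_\Delta,C[j])$ vanish for all large $j$. The conclusion of Lemma \ref{lem:z} is inherited by the powers of $z$. We may therefore assume that
\begin{equation}\label{eq:vanish}
\Hom(\one[-d],C)=0 .
\end{equation}

Let $Q$ be the cone of the morphism of kernels $\iota z\ell:\Pi[d]\to\Pi$. It is locally constant on $M\times M$, and its stalks have finite-dimensional total cohomology. Define
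\begin{equation}
D:=\operatorname{fib}\big(\one\to\Pi\to Q\big)[-d].
\end{equation}
Thus there is an exact triangle
\begin{equation}\label{eq:triangle}
Q[-d-1]\longrightarrow D\longrightarrow\one[-d].
\end{equation}
The next proposition says that $D$ behaves like the kernel of a negative loop.

\begin{Prop}\label{prop:D}
The kernel $D$ has the following properties.
\begin{enumerate}
\item It is bounded and cohomologically constructible, and $\ms(D)$ lies in the union of the zero section and the conormal bundle of the diagonal.
\item $\Pi D\cong\Pi$.
\item $K_\psi DK_\psi^{-1}\cong D$ for every $\psi\in\G$.
\item There is a $\Pi$-equivalence $D\to K_{\theta^{-1}}$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) follows from \eqref{eq:triangle}.

(2) Applying $\Pi$ to the morphism $\one\to Q$ gives the morphism $\Pi\to Q$, whose fibre is $\Pi[d]$.

(3) The functor $\ell K_\psi^{-1}$ is left adjoint to $K_\psi\iota$, and its unit is the conjugate by $K_\psi$ of the unit $\one\to\Pi$. The isomorphism $K_\psi\iota\cong\iota$ of Lemma \ref{lem:loc} identifies this adjunction with $(\ell,\iota)$. It therefore identifies the conjugate of the diagram
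\[
\one\longrightarrow\iota\ell\xleftarrow{\ \iota z\ell\ }\iota\ell[d]
\]
with the diagram itself. The kernel $D$ is built from this diagram by taking a cone and a fibre.

(4) We first claim that $\RHom(Q,C)=0$. For $x\in M$ let $C_x$ and $Q_x$ be the images of the skyscraper sheaf $\Q_x$ under $C$ and $Q$. These are the restrictions of the two kernels to a slice of $M\times M$. Since $\Pi C=0$, we have $\RHom(C_x,L)=0$ for all $L\in\Loc(M)$. Take $L=Q_x\otimes\omega_M$, where $\omega_M$ is the dualizing sheaf. By Verdier duality,
\[
0=\RHom(Q_x^\vee\otimes C_x,\omega_M)=\mathrm{R}\Gamma(M;Q_x^\vee\otimes C_x)^* .
\]
Here $Q_x^\vee$ is the dual local system. As $x$ is arbitrary, proper base change gives $\RHom(Q,C)=\mathrm{R}\Gamma(M\times M;Q^\vee\otimes C)=0$, as claimed.

Together with \eqref{eq:vanish} and \eqref{eq:triangle} this shows that $\Hom(D,C)=0$. Consider the $\Pi$-equivalence
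\[
D\longrightarrow\Pi D\cong\Pi\cong\Pi K_{\theta^{-1}} .
\]
Its composition with the morphism to $C$ vanishes, so it lifts to a morphism $D\to K_{\theta^{-1}}$. The lift is a $\Pi$-equivalence, because the unit $K_{\theta^{-1}}\to\Pi K_{\theta^{-1}}$ is one.
\end{proof}

\subsection{The spectral number}

As in \cite{AM}, the spectral number records the first level at which a lift exists. The levels are now indexed by the powers of $D$, with $D^0=\one$.

\begin{Def}
For $\varphi\in\G$ put
\begin{equation}
\bar c(\varphi):=\min\big\{j\ge0\;\big|\;\text{there is a $\Pi$-equivalence }D^j\to K_\varphi\big\}.
\end{equation}
\end{Def}

\begin{Prop}\label{prop:formal}
The number $\bar c(\varphi)$ is finite, $\bar c(\theta^{-1})\le1$, and statements \emph{(1)--(3)} of Theorem \ref{thm:R} hold.
\end{Prop}

\begin{proof}
Let $a$ be a $\Pi$-equivalence of kernels. Then $aB$ is a $\Pi$-equivalence for every kernel $B$, and $Ba$ is one whenever $\Pi B\cong\Pi$. The latter condition holds for $B=K_\psi$ and for $B=D^j$, by Lemma \ref{lem:loc} and Proposition \ref{prop:D}(2).

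Clearly $\bar c(\id)=0$. Given $\Pi$-equivalences $a:D^i\to K_\varphi$ and $b:D^j\to K_\psi$, the composite
\[
D^{i+j}\xrightarrow{\ D^ib\ }D^iK_\psi\xrightarrow{\ aK_\psi\ }K_\varphi K_\psi\cong K_{\varphi\psi}
\]
is a $\Pi$-equivalence. This proves subadditivity. By Proposition \ref{prop:D}(3), the morphism $K_\psi aK_\psi^{-1}$ gives a $\Pi$-equivalence $D^i\to K_{\psi\varphi\psi^{-1}}$. This proves conjugation invariance. If $\varphi\le\psi$, then (S2) and Lemma \ref{lem:loc} give a $\Pi$-equivalence $K_\varphi\to K_\psi$, and so $\bar c(\psi)\le\bar c(\varphi)$.

Finally, $\bar c(\theta^{-1})\le1$ by Proposition \ref{prop:D}(4). Every $\varphi$ satisfies $\theta^{-j}\le\varphi$ for some integer $j\geq 0$, and then $\bar c(\varphi)\le j$.
\end{proof}

The next statement plays the role of spectrality: a lift can only be lost at a discriminant point.

\begin{Prop}\label{prop:spectral}
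Let $\varphi$ be represented by a path $\{\varphi_t\}_{0\le t\le1}$ such that $\varphi_t$ has no discriminant point for $0<t\le1$. Then $\bar c(\varphi)\le1$.
\end{Prop}

\begin{proof}
Extend the path a little beyond both ends, and let $K$ be its quantization. Having no discriminant point is an open condition, so it holds for all $t$ in some interval $J=(0,1+\delta)$. For small $t_0>0$ the class of the path up to time $t_0$ is $\ge\theta^{-1}$. By Proposition \ref{prop:D}(4), (S2) and Lemma \ref{lem:loc} there is a $\Pi$-equivalence $a:D\to K_{t_0}$.

Let $\mathbf D$ be the pullback of $D$ to $M\times M\times J$, and let $q$ be the projection of this space to $J$. For $t\in J$, a covector $(\varphi_t(p),-p)$ with $p\ne0$ is never conormal to the diagonal, since otherwise $\varphi_t(p)=p$. By Proposition \ref{prop:D}(1), it follows that $\ms(\mathbf D)\cap\ms(K)$ and $\ms(D)\cap\ms(K_t)$ lie in the zero sections. So \cite[Proposition 5.4.14]{KS} applies and gives
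\[
\sHom(\mathbf D,K)\cong\mathbf D'\otimes K,\qquad\sHom(D,K_t)\cong D'\otimes K_t,
\]
where the prime denotes the dual $\sHom(\cdot,\Q)$. The same proposition gives
\[
\ms\big(\sHom(\mathbf D,K)\big)\subset\ms(K)-\ms(\mathbf D).
\]
For the reason just given, the right-hand side contains no non-zero covector whose component along $M\times M$ vanishes.

As $q$ is proper, the sheaf $V:=q_*\sHom(\mathbf D,K)$ is locally constant on $J$ by \cite[Proposition 5.4.4]{KS}. By the two isomorphisms above and proper base change, restriction to the slice at $t$ identifies $V_t$ with $\RHom(D,K_t)$. Hence $a$ extends to a morphism $\mathbf a:\mathbf D\to K$ over all of $J$.

The source and the target of $\Pi\mathbf a$ are locally constant on the connected manifold $M\times M\times J$, by Proposition \ref{prop:D}(2) and Lemma \ref{lem:loc}. This morphism is an isomorphism at $t=t_0$, and so it is one everywhere. Its slice at $t=1$ shows that $\mathbf a_1:D\to K_\varphi$ is a $\Pi$-equivalence.
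\end{proof}

\begin{Prop}\label{prop:growth}
One has $\bar c(\theta^{-T})\to\infty$ as $T\to\infty$.
\end{Prop}

\begin{proof}
Fix $j\ge0$. We show that for all large $T$ there is no $\Pi$-equivalence $D^j\to K_{\theta^{-T}}$.

Choose distinct points $x,y\in M$ and put $\F:=D^j\Q_x$. Then $\Pi\F\cong\Pi\Q_x$, and this sheaf has a non-zero stalk at $y$ by (S3). Taking cohomology of stalks commutes with filtered colimits. So by (S4), for all large $T$ the unit
\begin{equation}\label{eq:unit}
K_{\theta^T}\F\longrightarrow\Pi K_{\theta^T}\F\cong\Pi\F
\end{equation}
is non-zero on the cohomology of the stalks at $y$.

Suppose that $a:D^j\to K_{\theta^{-T}}$ is a $\Pi$-equivalence for such a $T$. Compose it on the left with $K_{\theta^T}$ and evaluate on $\Q_x$. We obtain a $\Pi$-equivalence $b:K_{\theta^T}\F\to\Q_x$. By naturality of the unit, the morphism \eqref{eq:unit} is the composite
\[
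K_{\theta^T}\F\xrightarrow{\ b\ }\Q_x\longrightarrow\Pi\Q_x\xrightarrow{\ (\Pi b)^{-1}}\Pi K_{\theta^T}\F .
\]
This vanishes at $y$, because $\Q_x$ does. We have reached a contradiction.
\end{proof}

Theorem \ref{thm:R} is the combination of Propositions \ref{prop:formal}, \ref{prop:spectral} and \ref{prop:growth}.

\appendix

\section{The periodicity class}\label{app:z}

\begin{proof}[Proof of Lemma \ref{lem:z}]
Let $X$ be the rationalization of the simply connected manifold $M$. The map $C_*(\Omega M;\Q)\to C_*(\Omega X;\Q)$ is a quasi-isomorphism of algebras. So $\Loc(M)$ is equivalent to the category $\Loc(X)$ of $\infty$-local systems of $\Q$-vector spaces on $X$.

Let $u\in H^e(M;\Q)$ generate the cohomology ring. If $e$ is odd then $X=K(\Q,e)$, and we put $d:=e-1$. If $e$ is even, let $m\ge2$ be minimal with $u^m=0$. Then $X$ is the homotopy fibre of the map $K(\Q,e)\to K(\Q,me)$ given by the $m$th power, and we put $d:=me-2$.

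In both cases $d$ is even and positive, and $X$ is the total space of a principal bundle for the group $\Gamma=K(\Q,d+1)$. The inclusion of an orbit takes a non-zero element $\gamma\in\pi_{d+1}(\Gamma)$ to a non-zero element $\zeta\in\pi_{d+1}(X)=\pi_d(\Omega X)$. The graded vector space $\pi_*(\Omega X)$ is spanned by $\zeta$ and, if $e$ is even, by one further element of odd degree $e-1$.

The group $\Gamma$ acts on $X$, and hence on $\Loc(X)$ by $\Q$-linear autoequivalences. This gives a homomorphism
\[
\pi_{d+1}(\Gamma)\longrightarrow\pi_{d+1}\mathrm{Aut}(\Loc(X))\cong\pi_d\mathrm{Aut}(\id)\cong\Hom(\id[d],\id).
\]
Let $z$ be the image of $\gamma$. On the stalk $(P_x)_x=C_*(\Omega X;\Q)$ it acts, up to sign, as multiplication by the Hurewicz image of $\zeta$.

By the Milnor--Moore theorem \cite{MM}, $H_*(\Omega X;\Q)$ is the universal enveloping algebra of $\pi_*(\Omega X)$. By the Poincar\'e--Birkhoff--Witt theorem it is a free module of rank one or two over $\Q[\zeta]$. Multiplication by $\zeta$ is thus injective, with a cokernel of dimension at most two. The cone of $z:P_x[d]\to P_x$ is locally constant and $M$ is connected, so all its stalks have finite-dimensional total cohomology.
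\end{proof}

\end{document}
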